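\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\comi}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp regularization up to the boundary]{Sharp regularization effect up to the boundary for the non-cutoff Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the smoothing effect of the Boltzmann equation without angular cutoff reaches the boundary of a smooth bounded domain. We consider bounded weak solutions of arbitrary size, with polynomial decay and without vacuum, under in-flow or diffuse boundary conditions. All of them are continuous up to the boundary at positive times if and only if the angular singularity is strong ($s\ge1/2$) or the domain is convex. In the remaining case, which includes Maxwellian molecules and all hard inverse power laws in any non-convex domain, discontinuities form from smooth data arbitrarily close to equilibrium. For in-flow data, when $s>1/2$ or the domain is convex, solutions are H\"older continuous up to the boundary with every exponent below $s/(1+s)$, and no exponent above this value is possible. The main tool is an explicit family of homogeneous barriers at the grazing set.
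\end{abstract}

\maketitle

\section{Introduction and main result}

Solutions of a diffusion equation are smooth at positive times, however rough the initial datum. The Boltzmann equation without angular cutoff has a similar property, although it diffuses only in velocity, and in the absence of walls this effect has been measured precisely. Chen, Li and Xu \cite{CLX} proved, for Maxwellian molecules and hard potentials on the torus, that small perturbations of a Maxwellian become analytic when the angular singularity is strong, and Gevrey regular of index $\frac1{2s}$ when it is mild. In this work we ask how much regularization survives at a wall. The answer depends on the same distinction between strong and mild singularities, which now decides whether the solution is continuous at all.

Let $\Omega\subset\R^3$ be a bounded connected open set with smooth boundary. The Boltzmann equation in $\Omega$ is
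\begin{equation}\label{eq}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0,
\end{equation}
where
\[
Q(f,g)=\int_{\R^3}\int_{\mathbb S^2}B(v-v_*,\sigma)\,(f'_*g'-f_*g)\,d\sigma\,dv_* .
\]
Primes and stars indicate evaluation at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
With $\theta$ the angle between $v-v_*$ and $\sigma$, we assume throughout that
\begin{equation}\label{kern}
B=|v-v_*|^\gamma b(\cos\theta),\qquad -3<\gamma\le1,\quad 0<s<1,\quad \gamma+2s\le2 ,
\end{equation}
where $b$ is supported in $\theta\le\pi/2$ and $\theta^{2+2s}b(\cos\theta)$ extends to a positive continuous function on $[0,\pi/2]$. As in \cite{CLX}, the singularity is called strong if $s\geq 1/2$ and mild otherwise. Inverse power laws satisfy these assumptions with $\gamma=1-4s$. For them, Maxwellian molecules and hard potentials have $s\le1/4$.

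Let $\nu(x)$ be the \emph{inward} unit normal. The set $(0,T)\times\partial\Omega\times\R^3$ splits into the incoming part $\Sigma_-=\{v\cdot\nu>0\}$, the outgoing part $\Sigma_+=\{v\cdot\nu<0\}$ and the grazing set $\Sigma_0=\{v\cdot\nu=0\}$. We impose $F=G$ on $\Sigma_-$. For the \emph{in-flow} condition $G$ is prescribed. For \emph{diffuse reflection},
\begin{equation}\label{diff}
G(t,x,v)=\sqrt{2\pi}\,\mu(v)\int_{u\cdot\nu<0}F(t,x,u)\,|u\cdot\nu|\,du,\qquad \mu=(2\pi)^{-\frac32}e^{-\frac{|v|^2}2}.
\end{equation}

We first recall the earlier work. The diffusive nature of the non-cutoff operator was established by Alexandre, Desvillettes, Villani and Wennberg \cite{ADVW}. Away from walls, Imbert and Silvestre proved H\"older and then $C^\infty$ estimates for large solutions with controlled macroscopic quantities \cite{IS,IS2}. Gevrey and analytic regularity near equilibrium is studied in \cite{DLL,CLX,LLW}. In bounded domains, Ouyang and Silvestre \cite{OS} obtained conditional $L^\infty$ bounds, and Deng \cite{Deng} constructed solutions near equilibrium.

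Boundary regularity is much better understood in two neighbouring theories. With angular cutoff, solutions are continuous away from the grazing set in strictly convex domains (Guo \cite{Guo}; see also \cite{GKTT}). In non-convex domains, Kim \cite{Kim} showed that discontinuities are created at the grazing set and travel into the gas. For second order kinetic Fokker--Planck equations, by contrast, solutions are H\"older continuous up to the boundary with no convexity assumption. See \cite{HJV,Sil2,Zhu}, the recent works \cite{RW,KW}, and \cite{OW} for the Landau equation. We are not aware of an earlier result on the behaviour of solutions of \eqref{eq}--\eqref{kern} at the grazing set under either of our boundary conditions. Its smoothness in the interior suggests that the non-cutoff equation should follow the Fokker--Planck pattern. We show that this is false for mild singularities.

\subsection{Notations and function spaces}
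We write $z=(t,x,v)$, $m=1+2s$, $\T=\partial_t+v\cdot\nabla_x$, and
\[
\D=(0,T)\times\Omega\times\R^3,\qquad \D^*=(0,T)\times\overline\Omega\times\R^3 .
\]
Fix a smooth function $d$ on $\R^3$ that is positive in $\Omega$, equals the signed distance near $\partial\Omega$, and satisfies $|\nabla d|\le1$. We extend $\nu$ by $\nu=\nabla d$.

For a point $z_0$ and $r>0$, the \emph{$r$-coordinates} $\tilde z$ of $z$ at $z_0$ are defined by
\[
z=(t_0+r^{2s}\tilde t,\ x_0+r^{2s}\tilde t\,v_0+r^m\tilde x,\ v_0+r\tilde v).
\]
Put $\|z\|=\max(|t|^{1/2s},|x|^{1/m},|v|)$, and let $\delta(z,z_0)=\|\tilde z\|$ for $r=1$. This is the usual kinetic distance. It is symmetric and satisfies the triangle inequality, both up to constant factors. The backward cylinders are $Q_r(z_0)=\{t\le t_0,\ \delta(z,z_0)<r\}$. A function is $C^\alpha$ on a set if $|f(z)-f(z')|\le C\delta(z,z')^\alpha$ there. In the velocity variable this is ordinary H\"older continuity.

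\begin{definition}\label{def}
A \emph{solution} is a function $F$ on $\D$, together with a boundary value $F_b$, with the following properties. For some $N,M_0>0$,
\begin{equation}\label{bounds}
0\le F,\,F_b,\,F_0\le N\comi v^{-6},\qquad \int_{\R^3}F\,dv\ge M_0\qquad\text{a.e.}
\end{equation}
For every $R$ we have $F\in L^2((0,T)\times\Omega;H^s(B_R))$. On $\Sigma_-$ we have $F_b=G$, where $F_b$ is used in the integral in \eqref{diff}. Finally, for $\varphi\in C_c^\infty([0,T)\times\overline\Omega\times\R^3)$,
\begin{equation}\label{weak}
-\int_\D F\,\T\varphi=\int_\D Q(F,F)\varphi+\int_{\Sigma_-\cup\Sigma_+}F_b\,\varphi\;v\cdot\nu+\int_{\Omega\times\R^3}F_0\,\varphi|_{t=0}.
\end{equation}
\end{definition}

As usual, $\int Q(f,g)\varphi\,dv$ means $\iiint Bf_*g\,(\varphi'-\varphi)$. No smallness of $N$ or $T$ is assumed.

\subsection{Statement of the main result}

\begin{theorem}\label{main}
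Let $F$ be a solution, either with diffuse reflection or with an in-flow datum $G$ continuous on $\Sigma_-\cup\Sigma_0$.
\begin{enumerate}
\item[(i)] $F$ extends continuously to $\D^*\setminus\Sigma_0$. If $s\ge1/2$ or $\Omega$ is convex, it extends continuously to $\D^*$.
\item[(ii)] Consider the in-flow condition, and suppose that $s>1/2$ or $\Omega$ is convex. If
\[
0<\alpha<\frac{s}{1+s}
\]
and $G$ is $C^\alpha$ on compact subsets of $\Sigma_-\cup\Sigma_0$, then $F$ is $C^\alpha$ on compact subsets of $\D^*$. If $s=1/2$ and $\Omega$ is arbitrary, the same holds on each compact set for $\alpha$ below a positive threshold, determined by \eqref{crit}.
\end{enumerate}
\end{theorem}

Both the geometric condition and the exponent are optimal, even near equilibrium.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item[(i)] Suppose that $s<1/2$ and $\Omega$ is not convex. Take diffuse reflection, or the in-flow datum $G=\mu$. For every $\eps\in(0,1)$ there are $\phi\in C_c^\infty(\Omega\times\R^3)$ with $0\le\phi\le1$, a solution with $F_0=\mu+\eps\phi$, and a point $(t_0,x_0,v_1)\in\Sigma_0$ such that
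\[
\liminf_{\eta\downarrow0}\big|F(t_0,x_0,v_1-\eta\nu)-F(t_0,x_0,v_1+\eta\nu)\big|\ge\eps/4 .
\]
\item[(ii)] Let $s$ and $\Omega$ be arbitrary, $G=\mu$, and $\alpha_1>s/(1+s)$. For every small $\eps>0$ there are $\phi\in C_c^\infty(\overline\Omega\times\R^3)$ with $0\le\phi\le1$, vanishing near the incoming and grazing boundary, a solution with $F_0=\mu+\eps\phi$, and a point $(t_0,x_0,0)\in\Sigma_0$ such that
\[
\lim_{\eta\downarrow0}\eta^{-\alpha_1}\big(F(t_0,x_0,-\eta\nu)-F(t_0,x_0,\eta\nu)\big)=+\infty .
\]
\end{enumerate}
\end{theorem}

The solutions in Theorem \ref{sharp} come from the next statement, which also shows that Theorem \ref{main} applies to large data.

\begin{proposition}\label{exist}
Let $0<a\le1/2$ and $N_0,\delta_0>0$. There are $T,N,M_0>0$ with the following property. Suppose that $0\le F_0\le N_0e^{-a|v|^2}$ and $F_0\ge\delta_0$ for $|v|\le2$. Then there is a solution on $(0,T)$ satisfying \eqref{bounds}, for diffuse reflection and for any in-flow datum with $0\le G\le N_0e^{-a|v|^2}$.
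\end{proposition}

\begin{remark}
In Theorem \ref{sharp}(i) the datum equals $\mu$ near the wall, so it is compatible with the boundary condition to every order. By Theorem \ref{main}(i) the discontinuity stays on $\Sigma_0$. Thus a mild angular singularity prevents the propagation of the discontinuity found in \cite{Kim}, but not its formation.
\end{remark}

\begin{remark}
Like the results of \cite{IS,IS2}, Theorem \ref{main} is conditional for large times: it holds as long as \eqref{bounds} does. We do not treat the endpoint $\alpha=s/(1+s)$. For diffuse reflection we prove continuity but no H\"older estimate.
\end{remark}

\subsection{Origin of the threshold and of the exponent}
The following picture is not used in the proofs. Follow a particle backward for a short time $\tau$ from a grazing point. Collisions change its velocity by about $\tau^{1/2s}$, and hence its position by about $\tau^{1+1/2s}$. Meanwhile a concave wall bends away from the free trajectory by about $\tau^2$. If $s>1/2$, collisions dominate and the particle meets the wall at once, so the solution takes the boundary value. If $s<1/2$, the particle escapes and brings its value from the interior of the gas.

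When curvature is negligible, the normal velocity behaves like a symmetric $2s$-stable process. Profeta and Simon \cite{PS} proved that the integral of this process keeps its sign up to time $t$ with probability $t^{-1/(2+2s)+o(1)}$. Time scales like velocity to the power $2s$, which suggests the exponent $s/(1+s)$.

\subsection{Difficulties and methodologies}
The equation is a linear integro-differential equation for $F$ whose kernel depends on $F$. This kernel is anisotropic and a priori only measurable in $(t,x)$, whereas a sharp exponent requires freezing it at a grazing point, where the continuity of $F$ is in question. We break this circle by first proving continuity away from $\Sigma_0$. The kernel is a velocity average and the grazing velocities form a null set, so the kernel is then continuous up to the boundary, even when $F$ is not.

On functions of the normal velocity, every frozen operator acts as a multiple of the one-dimensional fractional Laplacian. For the resulting problem in a half plane we construct explicit homogeneous functions of each degree $\alpha$. They are supersolutions for $\alpha<s/(1+s)$ and subsolutions for $\alpha$ slightly larger, so a single family gives both the estimate and its optimality. The discontinuity comes from a different barrier, attached to a cusp around the grazing ray.

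Some ingredients are borrowed. The interior H\"older estimate is that of \cite{IS}. Extension by zero across the boundary is used for second order equations in \cite{Sil2,Zhu}. Our improvement of the exponent away from the incoming boundary follows the approximation method of Caffarelli and Silvestre \cite{CS}. Gaussian barriers for short-time existence appear in \cite{HST}. The dependence of the exponent on an arctangent for $s=1/2$ resembles that for critical drifts in \cite{FR}.

\subsection{Arrangement of the paper}
Section \ref{s2} collects the properties of the collision operator and a comparison principle. Section \ref{s3} treats regularity away from the grazing set, and Section \ref{s4} constructs the barriers. Theorem \ref{main} is proved in Section \ref{s5}. Proposition \ref{exist} and Theorem \ref{sharp} are proved in Section \ref{s6}.

\section{Preliminaries}\label{s2}

Unless stated otherwise, velocities at which an operator is evaluated lie in a fixed ball $B_R$. Constants $C,c>0$ may depend on $R$, $B$, $\Omega$, $N$, $M_0$, the exponents in use and the compact set under consideration.

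\subsection{The collision operator}
Since $Q(F,F)$ depends on $b$ only through $b(\cos\theta)+b(-\cos\theta)$, we may redistribute $b$ over $[0,\pi]$, as in \cite{IS}, so that
\[
b(\cos\theta)=\beta(\theta)\,\sin^{-2-2s}\tfrac\theta2\;\cos^{\gamma+2s+1}\tfrac\theta2,\qquad \beta\in C([0,\pi]),\quad\beta>0 .
\]
Write $D_hg=g(v+h)+g(v-h)-2g(v)$. The Carleman representation and the cancellation lemma (see \cite{ADVW,Sil1} and \cite[Section 3]{IS}) give
\begin{equation}\label{carl}
Q(F,g)=Lg+c_Fg,\qquad Lg=\frac12\int D_hg\;K_z(h)\,dh,\qquad c_F=C_b\,F*_v|\cdot|^\gamma\ge0,
\end{equation}
where $K_z(h)=k(z,h)|h|^{-3-2s}$ and
\begin{equation}\label{k}
k(z,h)=4\int_{y\perp h}F(t,x,v+y)\,|y|^{\gamma+2s+1}\beta(\theta)\,dy,\qquad \tan\frac\theta2=\frac{|h|}{|y|}.
\end{equation}
As $-2<\gamma+2s+1\le3$, the bounds \eqref{bounds} imply $k+c_F\le C$. In $r$-coordinates the equation reads $(\T-L)F=r^{2s}c_FF$, with $k(z,h)$ replaced by $k(z,rh)$. Hence all the bounds below persist under rescaling with $r\le1$.

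Define $k^0$, $K_z^0$ and $L^0_z$ by replacing $\beta(\theta)$ with $\beta(0)$. We regard $L_z^0$ as an operator with constant coefficients. For the unit sphere we have the identity
\begin{equation}\label{fub}
\int_{\mathbb S^2}\int_{y\perp e}f(y,e)\,dy\,de=\int_{\R^3}\frac1{|y|}\int_{e\perp y}f(y,e)\,de\,dy .
\end{equation}
It shows that the symbol of $-L_z^0$ is
\[
\psi_z(\xi)=C\int F(t,x,v+y)\,|y|^\gamma\,|y\wedge\xi|^{2s}\,dy .
\]
By \eqref{bounds}, a fixed amount of mass lies in a fixed ball and outside a thin tube around any line. Therefore
\begin{equation}\label{sym}
c|\xi|^{2s}\le\psi_z(\xi)\le C|\xi|^{2s}.
\end{equation}

We use three known estimates. Part (a) is in \cite[Sections 3--5]{IS}. Part (b) is \cite[Theorem 1.5]{IS} after scaling, its hypotheses on the kernel being verified in \cite[Section 3]{IS}. Part (c) is the coercivity estimate of \cite{ADVW}.

\begin{lemma}\label{known}
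Let $F$ satisfy \eqref{bounds}.
\begin{enumerate}
\item[(a)] $\|Lg\|_{H^{-s}(B_R)}\le C(\|g\|_{H^s(B_{2R})}+\|g\|_{L^\infty(\R^3)})$.
\item[(b)] There is $\alpha_0>0$ with the following property. Let $r\le1$ and $Q_r(z_0)\subset\D\cap\{|v|\le R\}$. If a bounded $g\in L^2_{t,x}H^s_{v,\rm loc}$ solves $(\T-L)g=S$ in $Q_r(z_0)$, then for $z,z'\in Q_{r/2}(z_0)$,
\[
|g(z)-g(z')|\le C\big(\delta(z,z')/r\big)^{\alpha_0}\big(\|g\|_\infty+r^{2s}\|S\|_{L^\infty(Q_r(z_0))}\big).
\]
Here $\|g\|_\infty$ is taken over all $v\in\R^3$ and all $(t,x)$ in the projection of $Q_r(z_0)$.
\item[(c)] $\|g\|^2_{H^s(B_R)}\le C\iiint BF_*(g'-g)^2+C\|g\|_{L^2}^2$.
\end{enumerate}
\end{lemma}

In particular, solutions are continuous in $\D$.

For $0<\alpha<\min(1,2s)$ and $\rho>0$, put $\omega_\rho(h)=\min(\rho^{\alpha-2}|h|^2,|h|^\alpha)$. Then
\begin{equation}\label{om}
\int\omega_\rho(h)K_z(h)\,dh\le C\rho^{\alpha-2s}.
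\end{equation}
In coordinates at a given point we use the gauge
\[
\Pi_\iota=\big(\iota^6+|t|^{3/s}+|x|^{6/m}+|v|^6\big)^{1/6},\qquad \Pi=\Pi_0,\qquad \|z\|\le\Pi\le C\|z\| .
\]
Differentiation gives $|\T\Pi_\iota^\alpha|\le C\Pi_\iota^{\alpha-2s}$ and $|D_h\Pi_\iota^\alpha|\le C\omega_{\Pi_\iota}(h)$. Thus, uniformly in $\iota>0$,
\begin{equation}\label{Pi}
|(\T-L)\Pi_\iota^\alpha|\le C\Pi_\iota^{\alpha-2s}.
\end{equation}
We also fix a smooth $\Xi$ with values in $[0,1]$, equal to $0$ for $\|z\|\le1/2$ and to $1$ for $\|z\|\ge1$. Put $\Xi_\varrho(z)=\Xi(t/\varrho^{2s},x/\varrho^m,v/\varrho)$. On $\{\|z\|\le\varrho\}$, scaling gives
\begin{equation}\label{Xi}
|(\T-L)\Xi_\varrho|\le C\varrho^{-2s},\qquad |(\T-L)(\Xi_\varrho\Pi^\alpha)|\le C\varrho^{\alpha-2s}.
\end{equation}

\subsection{A comparison principle}
A \emph{barrier} is a function $U$ that is bounded below, locally Lipschitz up to the boundary, and $C^2$ in $v$ with locally bounded derivatives, and that satisfies $|U|\le C\comi v^\alpha$ for some $\alpha<2s$.

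\begin{lemma}\label{comp}
Let $F$ be a solution and $U$ a barrier on $[t_1,t_2]\subset[0,T]$, and fix a sign. Suppose that $\{\pm F>U\}\cap\{t_1<t<t_2\}$ lies in a compact set $\K$, and that
\begin{itemize}
\item $\pm G\le U$ on the part of $\Sigma_-$ in a neighbourhood of $\K$;
\item $\pm F\le U$ at $t=t_1$, meaning $\pm F_0\le U$ if $t_1=0$;
\item $(\T-L)U\ge\pm c_FF$ on $\{\pm F>U\}$.
\end{itemize}
Then $\pm F\le U$ in $\D\cap\{t_1<t<t_2\}$.
\end{lemma}

\begin{proof}
Let $u=(\pm F-U)\mathbf 1_\D$ and $S=\pm c_FF-(\T-L)U$. Let $O$ be a small neighbourhood of $\K$, intersected with $\{t_1<t<t_2\}$, or with $\{t<t_2\}$ if $t_1=0$. By \eqref{weak} and the signs of the data,
\[
\T u\le f:=(Lu+S)\mathbf 1_\D\qquad\text{in }O\setminus\overline{\Sigma_+}.
\]
Locally $u\in L^2_{t,x}H^s_v$ and $f\in L^2_{t,x}H_v^{-s}$, by Lemma \ref{known}(a).

The maps $z\mapsto(t+t',x+x'+tv',v+v')$ commute with $\T$ and act continuously on both spaces. Average over them with a mollifier, multiply by the positive part of the regularized $u$, and pass to the limit. This gives
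\begin{equation}\label{kato}
-\int u_+^2\,\T\varphi\le2\iint\langle f,u_+\varphi\rangle\,dx\,dt
\end{equation}
for test functions $\varphi\ge0$ supported in $O\setminus\overline{\Sigma_+}$.

We claim that \eqref{kato} holds for $\varphi\geq0$ supported in $O$. Let $w=v\cdot\nu(x)$. Take a smooth nondecreasing $\chi$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$, and put
\[
\zeta=1-\big(1-\chi(d/\iota_1)\big)\big(1-\chi(w/\iota_2)\big).
\]
This function vanishes near $\overline{\Sigma_+}$. On bounded subsets of $\D$,
\[
\T\zeta\le C\frac{\iota_2}{\iota_1}\mathbf 1_{d<2\iota_1,\ 0<w<2\iota_2}+\frac C{\iota_2}\mathbf 1_{d<2\iota_1,\ \iota_2<w<2\iota_2},
\]
and the right-hand side has integral $O(\iota_2^2+\iota_1)$. For fixed $\iota_2$, we have $u_+\varphi\zeta\to u_+\varphi$ in $L^2_{t,x}H^s_v$ as $\iota_1\to0$. Apply \eqref{kato} to $\varphi\zeta$, let $\iota_1\to0$ and then $\iota_2\to0$. Since $u_+$ is bounded, the claim follows.

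By convexity, $2u_+Lu\le L(u_+^2)$ for smooth functions. This extends to our $u$ in the sense of distributions, by mollifying $F$ in $v$ and using Lemma \ref{known}(a). Also $Su_+\le0$. Take $\varphi=\varphi_1(z)\varphi_2(t)$, with $\varphi_2\geq0$, $0\le\varphi_1\le1$ and $\varphi_1=1$ near $\K$. Then
\[
\langle L(u_+^2),\varphi_1\rangle\le\langle Q(F,u_+^2),\varphi_1\rangle=\iiint BF_*u_+^2\,(\varphi_1'-1)\le0 .
\]
Hence $\iint u_+^2\,dx\,dv$ is nonincreasing in time. If $t_1=0$, it vanishes for $t<0$. If $t_1>0$, it tends to zero as $t\downarrow t_1$ by interior continuity. In both cases $u_+=0$.
\end{proof}

Except in Subsection \ref{s63}, our barriers will satisfy $(\T-L)U\ge c_FF$, and so serve for both signs.

\section{Regularity away from the grazing set}\label{s3}

In this section $s$ and $\Omega$ are arbitrary, and $F$ is as in Theorem \ref{main}. For $z_0\in\D$, let $r_-(z_0)$ be the supremum of those $r\le1$ for which $Q_r(z_0)$ meets neither $\Sigma_-\cup\Sigma_0$ nor $\{t\le0\}$. If $r<r_-(z_0)$, then in $r$-coordinates at $z_0$,
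\begin{equation}\label{cone}
\{-1<t<0,\ |x|<|t|\}\times\R^3\subset\D .
\end{equation}
Indeed, for $|v|<1$ the backward ray $(t,tv,v)$, $-1<t\le0$, stays in $Q_1$. Its first contact with the wall would be a point of $\Sigma_-\cup\Sigma_0$.

\subsection{Continuity}

\begin{lemma}\label{out}
$F$ extends continuously to $\D\cup\Sigma_+$.
\end{lemma}

\begin{proof}
Near a point of $\Sigma_+$ we have $r_-(z_0)>r$ for a fixed $r>0$. Work in $r$-coordinates at such a point $z_0\in\D$. Fix $p\in(2s,m)$. For small $\tau>0$, put $\varrho=\tau^{1/p}$ and $z_\tau=(-\tau,0,0)$.

By \eqref{cone}, $Q_{\tau^{1/m}}(z_\tau)\subset\D$. Lemma \ref{known}(b) therefore gives
\[
|F-F(z_\tau)|\le\eta:=C(\varrho\tau^{-1/m})^{\alpha_0}\qquad\text{for }t=-\tau,\ \|z\|\le\varrho .
\]
On $[-\tau,0]$ use the barrier
\[
U=\pm F(z_\tau)+\eta+N\Xi_\varrho+C_1\varrho^{-2s}(t+\tau).
\]
The set $\{\pm F>U\}$ lies in $\{\|z\|\le\varrho\}$, which is away from $\Sigma_-$. By \eqref{Xi}, Lemma \ref{comp} applies for large $C_1$. So the oscillation of $F$ on $Q_{\tau^{1/2s}}\cap\D$ is at most $2\eta+C\tau\varrho^{-2s}$. This tends to zero with $\tau$, uniformly in $z_0$. Of two nearby points, the earlier lies in a small backward cylinder of the later. Hence $F$ is uniformly continuous near the given point of $\Sigma_+$.
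\end{proof}

By \eqref{weak}, $F_b$ agrees with this extension on $\Sigma_+$. By dominated convergence, the function $G$ in \eqref{diff} is then continuous on $\Sigma_-\cup\Sigma_0$. From now on the two boundary conditions can be treated together.

At a boundary point $z_1$ we use \emph{normal variables} $(y,w)$, where $w=\T y$ and
\begin{equation}\label{normal}
y=(x-x_1)\cdot\nu(x_1)\ \text{ if $\Omega$ is convex},\qquad y=d(x)\ \text{ otherwise}.
\end{equation}
In both cases $y\ge0$ on $\overline\Omega$. We abbreviate $\delta=\delta(z,z_1)$.

\begin{lemma}\label{in}
Let $z_1\in\Sigma_-$, $w_1=w(z_1)$ and $0<\alpha<\min(1,2s)$. Let $0<\varrho\le\min(1,w_1)$ be such that $\varrho^{2s}<t_1$ and $w_1/2\le w\le2w_1$ on $\{\delta\le\varrho\}$. Suppose that, for some $\ell\in\R$ and $A\ge1$,
\[
\pm G-\ell\le A\delta^\alpha\ \text{ on }\Sigma_-\cap\{\delta\le2\varrho\},\qquad \pm F-\ell\le A\delta^\alpha\ \text{ on }\D\cap\{\delta\ge\varrho\}.
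\]
Then $\pm F-\ell\le CA\delta^\alpha$ in $\D$, with $C$ independent of $\varrho$ and $w_1$.
\end{lemma}

\begin{proof}
Integrating $w$ along the ray through $z_1$ gives, for $\delta\le\varrho$,
\[
y\le2w_1\delta^{2s}+C\delta^m\le Cw_1\delta^{2s}.
\]
The function $Y=(y/w_1+\iota^{2s})^{\alpha/2s}$ does not depend on $v$. Since $\alpha<2s$, it satisfies $Y\le C\Pi_\iota^\alpha$ and $\T Y\ge c\,\Pi_\iota^{\alpha-2s}$ on $\{\delta\le\varrho\}$. By \eqref{Pi}, Lemma \ref{comp} applies to $U=\ell+A\Pi_\iota^\alpha+C_1AY$ for large $C_1$. Let $\iota\to0$.
\end{proof}

Take $\ell=\pm G(z_1)+\eta$, with $\varrho$ small and $A$ large. As $\eta>0$ is arbitrary, $F(z)\to G(z_1)$ when $z\to z_1$. Thus $F$ is continuous on $\D^*\setminus\Sigma_0$.

\subsection{Freezing the kernel}
Let $z_0\in\D^*$. The function $F(t_0,x_0,\cdot)$ is now defined almost everywhere and satisfies \eqref{bounds}, so $K^0_{z_0}$ makes sense. By \eqref{k} and \eqref{fub},
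\begin{multline}\label{kdiff}
\int_{\mathbb S^2}|k(z,re)-k^0(z_0,e)|\,de\\
\le C\int_{\R^3}\big|F(t,x,v+y)\beta(\theta)-F(t_0,x_0,v_0+y)\beta(0)\big|\,|y|^{\gamma+2s}\,dy ,
\end{multline}
where $\tan(\theta/2)=r/|y|$. As $(z,r)\to(z_0,0)$, the integrand tends to zero for almost every $y$, even if $x_0\in\partial\Omega$. By dominated convergence the integral tends to zero. The same argument shows that $k^0(z_0,\cdot)$ is continuous in $z_0$ with values in $L^1(\mathbb S^2)$, so the convergence is uniform on compact subsets of $\D^*$.

Let $0<\alpha<\min(1,2s)$. Splitting the integral below at a small fixed value of $|h|$, we conclude that for every $\eta>0$ there is $r_\eta>0$, uniform on compact sets, such that
\begin{equation}\label{freeze}
\int\omega_\rho(h)\,|K_z(h)-K^0_{z_0}(h)|\,dh\le\eta\rho^{\alpha-2s}\qquad\text{if }\delta(z,z_0)+\rho\le r_\eta .
\end{equation}

\subsection{Improvement of the exponent}
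For $z_0\in\D$ put
\[
\Theta(\rho)=\sup_{Q_\rho(z_0)\cap\D}|F-F(z_0)|,\qquad \Phi(r)=\sup_{\rho\ge r}\rho^{-\alpha}\Theta(\rho).
\]

\begin{proposition}\label{cordes}
Let $0<\alpha<s/(1+s)$ and let $\K\subset\D^*$ be compact. For $z_0\in\K\cap\D$ and all $r>0$,
\[
\Phi(r)\le C\big(1+\Phi(r_-(z_0))\big).
\]
\end{proposition}

\begin{proof}
We shall find $\lambda,r_0\in(0,1)$ and $A_1\ge1$, independent of $z_0$, such that
\begin{equation}\label{step}
\Theta(\lambda r)\le M(\lambda r)^\alpha,\qquad M=\max(1,\Phi(r)),\qquad\text{for }r<r_1:=\min\Big(r_0,\frac{r_-(z_0)}{A_1}\Big).
\end{equation}
This gives $\Phi(\lambda r)\le\max(1,\Phi(r))$ for $r<\lambda r_1$, and hence $\Phi\le\max(1,\Phi(\lambda r_1/2))$. Since $r_1\ge c\,r_-(z_0)$ and $\Theta$ is nondecreasing, the proposition follows.

Work in $r$-coordinates at $z_0$ and set $g=(F-F(z_0))/(Mr^\alpha)$. For $t\le0$,
\[
|g|\le\max(1,\|z\|)^\alpha,\qquad |(\T-L)g|\le Cr^{2s-\alpha}.
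\]
Let $A\ge2$ and $\eta\in(0,1)$ be fixed later. The constants $C$ below do not depend on them.

\smallskip
\emph{Step 1) Approximation at time $-1$.}
By \eqref{cone} at scale $A_1r$, the domain contains the cone $\{|x|<A_1|t|,\ -A_1^{2s}<t<0\}$. Choose $A_1>2A$, depending on $A$, so large that this cone contains the unit cylinder at every point with $t=-1$ and $\|z\|\le2A$. Apply Lemma \ref{known}(b) to $g$ multiplied by a cutoff in $v$ equal to $1$ for $|v|\le4A$. The discarded part contributes a bounded source because $\alpha<2s$. So $g(-1,\cdot)$ has a modulus of continuity on $\{\|z\|\le2A\}$ that depends only on $A$. Restricting to this set and mollifying, we obtain $g_1(x,v)$ with
\[
\|g_1\|_\infty\le CA^\alpha,\qquad\|g_1\|_{C^2}\le C_{A,\eta},\qquad |g(-1,\cdot)-g_1|\le\eta\ \text{ for }\|z\|\le A .
\]

\smallskip
\emph{Step 2) The frozen equation.}
Let $W$ be the symmetric stable process generated by $L^0=L^0_{z_0}$. With $\tau=t+1$, the function
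\[
H(t,x,v)=\mathbb E\,g_1\Big(x-\tau v-\int_0^\tau W_{\tau'}\,d\tau',\ v+W_\tau\Big)
\]
solves $(\T-L^0)H=0$ with $H(-1,\cdot)=g_1$. On $[-1,0]$ we have $|H|\le CA^\alpha$, and the derivatives of $H$ in $(x,v)$ up to order two are bounded by $C_{A,\eta}$.

For $1/2\le\tau\le1$, the law of $(\int_0^\tau W,W_\tau)$ has a density whose derivatives are bounded in $L^1$. To see this, split $W$ into two independent parts, made of the jumps of size at most $1$ and of the others. The first part has a smooth symbol $\psi^{(1)}$ with polynomially bounded derivatives, and $\psi^{(1)}(\xi)\ge c|\xi|^{2s}-C$ by \eqref{sym}. Moreover
\[
\int_0^\tau|\xi+\tau'\xi'|^{2s}\,d\tau'\ge c\,(|\xi|+|\xi'|)^{2s}
\]
by homogeneity and compactness. So the first part contributes a Schwartz density with uniform bounds. The second part acts by convolution with a probability measure.

For $-1/2\le t\le0$ it follows that the derivatives of $H$ in $(x,v)$ up to order two, and hence $\T H=L^0H$, are bounded by $CA^\alpha$. With $s_1=\min(1,2s)$ and $\lambda$ small,
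\begin{equation}\label{oscH}
\operatorname*{osc}_{Q_\lambda}H\le CA^\alpha\lambda^{s_1}.
\end{equation}

\smallskip
\emph{Step 3) Comparison.}
By \eqref{freeze} with $\rho=r$, we can choose $r_0$, depending on $A$ and $\eta$, so that
\[
|(\T-L)H|+|(\T-L)g|\le\eta\qquad\text{for }\|z\|\le A,\ -1\le t\le0 .
\]
By \eqref{Xi}, for large $C_1$ and then large $C_2$, Lemma \ref{comp} compares $\pm g$ with
\[
U=\pm H+\eta+C_1\Xi_A\Pi^\alpha+C_2(A^{\alpha-2s}+\eta)(t+1).
\]
Indeed $U\ge\pm g$ for $\|z\|\ge A$ and for $t=-1$, while $\{\|z\|\le A,\ t\leq0\}$ is away from $\Sigma_-$. Since $g(0)=0$, we obtain from \eqref{oscH}
\[
\sup_{Q_\lambda\cap\D}|g|\le C\big(A^{\alpha-2s}+\eta+A^\alpha\lambda^{s_1}\big).
\]
We have $\alpha<\frac s{1+s}<\frac{2ss_1}{2s+s_1}$, so there is $p$ with $\frac\alpha{2s-\alpha}<p<\frac{s_1-\alpha}\alpha$. Take $A=\lambda^{-p}$ and $\eta=\lambda$. The right-hand side is then at most $\lambda^\alpha$ for small $\lambda$. This proves \eqref{step}.
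\end{proof}

\section{Homogeneous barriers at the grazing set}\label{s4}

Let $\mathsf c>0$ and $\kappa\in\R$, with $\kappa=0$ unless $s=1/2$. Put $\vartheta=\arctan(\kappa/\mathsf c)$. On the half plane $\{y>0,\ w\in\R\}$ we consider
\[
\PP=w\partial_y+\kappa\partial_w+\mathsf c\,(-\partial_w^2)^s,\qquad \rho=y^{1/m}+|w| .
\]
For $0<\alpha<\min(1,2s)$ define
\[
q=\frac{2s-\alpha}m,\qquad \varphi_+=\frac{\pi q}2,\qquad\varphi_-=\frac{\pi\alpha}2+\frac{\vartheta(1+\alpha)}m,\qquad\Delta=\frac{\varphi_+-\varphi_-}2 .
\]
The number $\Delta$ is decreasing in $\alpha$ and smaller than $\pi/4$. It changes sign at
\begin{equation}\label{zero}
\alpha=\frac s{1+s}\quad\text{if }\kappa=0,\qquad\qquad\alpha=\frac{\pi-2\vartheta}{3\pi+2\vartheta}\quad\text{if }s=\frac12 .
\end{equation}

\begin{proposition}\label{bar}
There is a real continuous function $u$ on $\{y\ge0\}$, smooth for $y>0$, with $u(\lambda^my,\lambda w)=\lambda^\alpha u(y,w)$ for $\lambda>0$ and with the following properties.
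\begin{enumerate}
\item[(a)] $|u(y,w)-u(y',w')|\le C(|y-y'|^{1/m}+|w-w'|)^\alpha$. Moreover $|\partial_wu|\le C\rho^{\alpha-1}$, and the second differences in $w$ satisfy $|D_hu|\le C\omega_\rho(h)$.
\item[(b)] $\PP u=\Gamma(q)\sin\Delta\;y^{-q}$ for $y>0$.
\item[(c)] For some $C_0>0$ and all $w>0$,
\[
u(0,w)=C_0\sin\Delta\;w^\alpha,\qquad u(0,-w)=C_0\sin(\Delta+\pi\alpha)\,w^\alpha .
\]
\item[(d)] If $\Delta>0$ and $\alpha\le1/2$, then $u\ge0$.
\end{enumerate}
The constants are locally uniform in $(\mathsf c,\kappa)$.
\end{proposition}

\begin{proof}
\emph{Step 1) Definition.}
Let $\mathsf a=\mathsf c-i\kappa=|\mathsf a|e^{-i\vartheta}$ and
\[
\Psi(w)=\int_0^\infty e^{-iw\tau}e^{-\mathsf a\tau^m/m}\,d\tau .
\]
Up to a constant, $w^j\Psi^{(j)}$ is the Fourier transform of $\partial_\tau^j(\tau^je^{-\mathsf a\tau^m/m})\mathbf 1_{\tau>0}$, which has bounded variation. Hence $|\Psi^{(j)}(w)|\le C_j\comi w^{-1-j}$.

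For $\tau>0$, the operator $\kappa\partial_w+\mathsf c(-\partial_w^2)^s$ multiplies $e^{-iw\tau}$ by $\mathsf a\tau^{2s}$. An integration by parts in $\tau$ shows that it maps $\Psi$ to $1-iw\Psi$. Therefore
\begin{equation}\label{mode}
\PP\big[e^{i\xi y}\Psi(\xi^{1/m}w)\big]=\xi^{2s/m}e^{i\xi y},\qquad\xi>0 .
\end{equation}
We define
\begin{gather*}
E(y,w)=\int_0^\infty\big[e^{i\xi y}\Psi(\xi^{1/m}w)-\Psi(0)\big]\,\xi^{-1-\alpha/m}\,d\xi,\\
u=\operatorname{Im}(e^{-i\varphi}E),\qquad\varphi=\frac{\varphi_++\varphi_-}2 .
\end{gather*}
The integral converges absolutely and has the stated homogeneity.

\smallskip
\emph{Step 2) Proof of (a) and (b).}
Take $\chi\in C_c^\infty(0,\infty)$ with $\sum_{\lambda\in2^{\mathbb Z}}\chi(\xi/\lambda^m)=1$. Then
\begin{equation}\label{dyad}
E=\sum_{\lambda\in2^{\mathbb Z}}\lambda^{-\alpha}\big[E_0(\lambda^my,\lambda w)-E_0(0,0)\big],
\end{equation}
where $E_0(y,w)=\int e^{i\xi y}\Psi(\xi^{1/m}w)\chi(\xi)\xi^{-1-\alpha/m}d\xi$. Integration by parts in $\xi$ gives, for all $j,l,n$,
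\[
|\partial_y^l\partial_w^jE_0|\le C\comi y^{-n}\comi w^{-1-j}.
\]
In particular $E_0$ is bounded and Lipschitz, and summing \eqref{dyad} gives the H\"older estimate in (a). The series may be differentiated termwise for $y>0$. For $j=1,2$,
\[
|\partial_w^jE|\le C\sum_\lambda\lambda^{j-\alpha}\comi{\lambda\rho}^{-1-j}\le C\rho^{\alpha-j}.
\]
The bound on $D_hu$ follows from the case $j=2$ if $|h|\le\rho/2$, and from the H\"older estimate otherwise.

We may also apply $\PP$ termwise for $y>0$, since $\sum_\lambda\lambda^{2s-\alpha}\comi{\lambda^my}^{-n}$ converges. By \eqref{mode}, $\PP E$ is the Fourier transform of $\xi_+^{q-1}$ evaluated away from the origin:
\[
\PP E=\int_0^\infty e^{i\xi y}\xi^{q-1}\,d\xi=\Gamma(q)e^{i\varphi_+}y^{-q}.
\]
As $\varphi_+-\varphi=\Delta$, this proves (b).

\smallskip
\emph{Step 3) Proof of (c).}
Substitute $\xi=r^m$ and use $\int_0^\infty(e^{-ir\zeta}-1)r^{-1-\alpha}dr=\Gamma(-\alpha)(i\zeta)^\alpha$. Since $\Gamma(-\alpha)<0$, we find
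\begin{align*}
E(0,w)&=m\Gamma(-\alpha)(iw)^\alpha\int_0^\infty\tau^\alpha e^{-\mathsf a\tau^m/m}\,d\tau\\
&=-C_0|w|^\alpha\exp\Big(i\frac{\vartheta(1+\alpha)}m+i\frac{\pi\alpha}2\operatorname{sgn}w\Big).
\end{align*}
The phase is $\varphi_-$ for $w>0$ and $\varphi_--\pi\alpha$ for $w<0$. As $\varphi-\varphi_-=\Delta$, this proves (c).

\smallskip
\emph{Step 4) Proof of (d).}
We let the exponent increase from $0$ to the given value. Throughout this range $0<\Delta<\Delta+\pi\alpha<\pi$. On the compact set $\mathcal S=\{y\ge0,\ \rho=1\}$, the function $u$ depends continuously on $\alpha$.

As $\alpha\to0$, all parts of \eqref{dyad} stay bounded on $\mathcal S$ except $-E_0(0,0)\sum_{\lambda\ge1}\lambda^{-\alpha}$. Hence $\alpha E\to-m\Psi(0)$ uniformly on $\mathcal S$. The argument of $\Psi(0)$ is $\vartheta/m$, so
\[
\alpha u\longrightarrow m|\Psi(0)|\sin\Delta\big|_{\alpha=0}>0 .
\]
Suppose there is a first exponent for which $\min_{\mathcal S}u=0$. By (c), the minimum is attained at a point with $y>0$. By homogeneity, it is a global minimum on the half plane. There $\nabla u=0$ and $(-\partial_w^2)^su\le0$, so $\PP u\le0$. This contradicts (b).
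\end{proof}

\section{Regularization up to the boundary}\label{s5}

In this section $s\ge1/2$ or $\Omega$ is convex. For $z_1\in\Sigma_0$ we use the normal variables \eqref{normal} and put $\mathsf c=\psi_{z_1}(\nu(x_1))$. If $s>1/2$ or $\Omega$ is convex, we set $\kappa=0$ and $\alpha_*(z_1)=s/(1+s)$. In the remaining case $s=1/2$, and we set
\begin{equation}\label{crit}
\kappa=\nabla^2d(x_1)(v_1,v_1),\quad\vartheta=\arctan\frac\kappa{\mathsf c},\quad\alpha_*(z_1)=\min\Big(\frac13,\ \frac{\pi-2\vartheta}{3\pi+2\vartheta}\Big).
\end{equation}
By \eqref{sym}, $\alpha_*$ is bounded below by a positive constant on compact sets.

\subsection{Pointwise estimate at grazing points}

\begin{proposition}\label{graz}
Let $\K\subset\Sigma_0$ be compact and $0<\alpha<\inf_\K\alpha_*$. Let $z_1\in\K$, $\delta=\delta(z,z_1)$, $|\ell|\le N+1$ and $A\ge1$. If $\pm G-\ell\le A\delta^\alpha$ on $\Sigma_-$, then $\pm F-\ell\le CA\delta^\alpha$ in $\D$.
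\end{proposition}

\begin{proof}
Let $u$ be given by Proposition \ref{bar}. By \eqref{zero} we have $\Delta\ge c$, so $u\ge0$. For small $\iota>0$ put
\[
u_\iota(z)=u(y+\iota^m,w),\qquad\rho=(y+\iota^m)^{1/m}+|w| .
\]

First we claim that near $z_1$,
\begin{equation}\label{rhoPi}
\rho\le C\Pi_\iota .
\end{equation}
Recall that $w(z_1)=0$. If $\Omega$ is convex, then $y\le\delta^m$ and $|w|\le\delta$. Otherwise, Taylor's formula gives $y\le C(\delta^m+\delta^{4s})$ and $|w|\le C(\delta+\delta^{2s})$, and \eqref{rhoPi} follows because $s\ge1/2$.

On functions of $w=v\cdot\nabla y$, the operator $-L^0_{z_1}$ acts as $\psi_{z_1}(\nabla y)(-\partial_w^2)^s$. Therefore
\begin{multline*}
(\T-L)u_\iota=\PP u+(\T w-\kappa)\,\partial_wu\\
+\big(\psi_{z_1}(\nabla y)-\mathsf c\big)(-\partial_w^2)^su+(L^0_{z_1}-L)u_\iota ,
\end{multline*}
where $u$ and its derivatives are evaluated at $(y+\iota^m,w)$. Since $mq=2s-\alpha$, Proposition \ref{bar}(b) gives $\PP u\ge c\rho^{\alpha-2s}$.

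The other three terms are $o(1)\rho^{\alpha-2s}$ as $\delta+\iota\to0$, uniformly in $z_1\in\K$. For the last two, this follows from Proposition \ref{bar}(a), the continuity of $\nabla y$, and \eqref{freeze}. For the curvature term we use $|\partial_wu|\le C\rho^{\alpha-1}$ and distinguish three cases.
\begin{itemize}
\item If $\Omega$ is convex, then $\T w=\kappa=0$.
\item If $s>1/2$, then $\T w$ is bounded and $\rho^{\alpha-1}=\rho^{2s-1}\rho^{\alpha-2s}$.
\item If $s=1/2$ and $\Omega$ is not convex, then $\T w=\nabla^2d(x)(v,v)\to\kappa$.
\end{itemize}
With \eqref{rhoPi}, we obtain $\varrho>0$ such that $\varrho^{2s}<t_1$ and
\[
(\T-L)u_\iota\ge c\,\Pi_\iota^{\alpha-2s}\qquad\text{for }\delta\le\varrho,\ \iota\le\varrho .
\]

Now let $U=\ell+C_1A\Pi_\iota^\alpha+C_2Au_\iota$. For large $C_1$, we have $U\ge\pm G$ on $\Sigma_-$ and $U\ge\pm F$ for $\delta\ge\varrho$, because $u_\iota\ge0$. For large $C_2$, \eqref{Pi} gives $(\T-L)U\ge c_FF$ for $\delta\le\varrho$. By Lemma \ref{comp}, $\pm F\le U$. Let $\iota\to0$ and use $u\le C\rho^\alpha$ together with \eqref{rhoPi}.
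\end{proof}

\subsection{Proof of Theorem \ref{main}}
Continuity on $\D^*\setminus\Sigma_0$ was proved in Section \ref{s3}. Let $z_1\in\Sigma_0$ and $\eta\in(0,1)$. Since $G$ is bounded and continuous, Proposition \ref{graz} applies with $\ell=\pm G(z_1)+\eta$ and some large $A$. Hence $F(z)\to G(z_1)$ as $z\to z_1$. This proves (i).

For (ii), fix a compact set $\K\subset\D^*$ and a larger compact set $\K'$. We take $\K'$ to contain a neighbourhood of $\K$ in $\D^*$, and to contain $(t,x,v-(v\cdot\nu)\nu)$ whenever it contains a boundary point $(t,x,v)$. Let $\alpha<s/(1+s)$ be smaller than the infimum of $\alpha_*$ on $\K'\cap\Sigma_0$. We claim that
\begin{equation}\label{pt}
|F(z)-G(z_1)|\le C\delta(z,z_1)^\alpha\qquad\text{for }z\in\D,\ z_1\in\K'\cap(\Sigma_-\cup\Sigma_0).
\end{equation}
For $z_1\in\Sigma_0$ this is Proposition \ref{graz}. For $z_1\in\Sigma_-$, the point $(t_1,x_1,v_1-w_1\nu(x_1))$ is grazing and lies at distance $w_1$ from $z_1$. So
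\[
|F(z)-G(z_1)|\le C\big(\delta(z,z_1)+w_1\big)^\alpha .
\]
As in the proof of \eqref{rhoPi}, $|w-w_1|\le C\delta$ near $z_1$. Thus Lemma \ref{in} applies with $\varrho=cw_1$ and a uniform $A$, and gives \eqref{pt}.

Let $z_0\in\K\cap\D$. If $r_-(z_0)$ exceeds a small fixed constant, then $\Phi(r_-(z_0))\le C$ because $F$ is bounded. Otherwise $Q_{2r_-(z_0)}(z_0)$ contains a point $z_1\in\K'\cap(\Sigma_-\cup\Sigma_0)$, and \eqref{pt} gives the same bound. By Proposition \ref{cordes},
\[
|F(z)-F(z_0)|\le C\delta(z,z_0)^\alpha\qquad\text{for all }z\in\D\text{ with }t\le t_0 .
\]
The constant is uniform in $z_0$, and the estimate extends to the boundary by continuity. This proves (ii). \qed

\section{Existence of solutions and sharpness}\label{s6}

\subsection{Proof of Proposition \ref{exist}}
Let $Q_n$ be the collision operator restricted to $1/n\le\theta\le\pi-1/n$. The representation \eqref{carl} holds for $Q_n$, with a smaller kernel that is still even in $h$, and with a smaller constant $C_b\ge0$.

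\smallskip
\emph{Step 1) A Gaussian supersolution.}
Let $\varpi$ be smooth with values in $[\varpi_0,1]$, equal to $1$ on $[0,\infty)$ and to $\varpi_0$ on $(-\infty,-\varpi_0]$. Put
\[
U=\frac{N_0}{\varpi_0}\,e^{\Lambda t}e^{-a_t|v|^2}\varpi(v\cdot\nu(x)),\qquad a_t=a-\Lambda t,\qquad0\le t\le T\le\frac a{2\Lambda}.
\]
This function increases in $t$ and dominates the data. Its outgoing flux is at most $C_aN_0e^{\Lambda t}$. So for $\varpi_0$ small, depending only on $a$, the right-hand side of \eqref{diff} computed from $U$ is at most $U$ on $\Sigma_-$. Also $\T U\ge(\Lambda-C)\comi v^2U$.

We claim that for $0\le f\le U$ and all $v\in\R^3$,
\begin{equation}\label{gauss}
Q_n(f,U)\le C\comi v^2U ,
\end{equation}
with $C$ independent of $n$ and $\Lambda$. Write $h=re$ with $|e|=1$, and put $p=v\cdot e$. By \eqref{k}, the kernel of $f$ satisfies $k\le C\comi v^3e^{-a_tp^2}$. Moreover, $e^{-a_tp^2}U(v+re)/U(v)$ is the product of $e^{-a_t(p+r)^2}$ and a function of $r$ bounded in $C^2$. Hence
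\[
e^{-a_tp^2}\frac{D_{re}U}{U}\le\begin{cases}Cr^2e^{-cp^2},&r\le1,\\ Ce^{-a_t(r-|p|)^2},&r\ge1.\end{cases}
\]
The integral of the right-hand side against $r^{-1-2s}dr$ is at most $C\comi p^{-1-2s}$, and $\int_{\mathbb S^2}\comi{v\cdot e}^{-1-2s}de\le C\comi v^{-1}$. Since $c_f\le C\comi v$, this proves \eqref{gauss}. We fix $\Lambda$ so large that $\T U\ge Q_n(f,U)$.

\smallskip
\emph{Step 2) Approximate solutions.}
We solve
\[
\T F_n=Q_n(f_n,F_n),\qquad f_n(t)=F_n(t-1/n),\qquad F_n=F_0\ \text{ for }t\le0 .
\]
For diffuse reflection, the incoming datum at time $t$ is computed from the outgoing trace at time $t-1/n$, and is zero for $t<1/n$. On each time interval of length $1/n$ this is a linear in-flow problem. Integrate along characteristics and iterate on the gain term, starting from zero. The iterates increase and stay below $U$ by Step 1. We obtain a solution with $0\le F_n\le U$, and the same bound for its traces.

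Let $\chi$ be a nonzero smooth function with $0\le\chi\le1$, supported in $B_{1/2}$. The function $V=\delta_0\chi(v+\nu(x))-Ct$ is nonpositive on $\Sigma_-$ and for $|v|\ge2$, and lies below $F_0$ at $t=0$. For large $C$ it is a subsolution where it is positive, uniformly in $n$. The proof of Lemma \ref{comp} applies to the cutoff problem, where no Sobolev regularity is needed, and gives $F_n\ge V$. After decreasing $T$, we have $\int F_n\,dv\ge M_0>0$.

Multiplying the equation by $F_n$ and using the cancellation lemma gives
\begin{equation}\label{energy}
\int_0^T\!\!\int_\Omega\iiint B\,\mathbf 1_{1/n\le\theta\le\pi-1/n}\,(f_n)_*\,(F_n'-F_n)^2\le C .
\end{equation}

\smallskip
\emph{Step 3) Passage to the limit.}
Along a subsequence, $F_n$ and its traces converge weakly-$*$ to some $F$ and $F_b$. These satisfy \eqref{bounds} and the boundary condition, which is linear. For a test function $\varphi$,
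\[
\Big|\int_{\mathbb S^2}B\,\mathbf 1_{1/n\le\theta\le\pi-1/n}\,(\varphi'-\varphi)\,d\sigma\Big|\le C\|\varphi\|_{C^2}\big(|v-v_*|^{\gamma+1}+|v-v_*|^{\gamma+2}\big),
\]
and the integral converges as $n\to\infty$. In particular, $\T F_n$ is bounded in $L^2_{t,x}H^{-4}_{v,\rm loc}$. By the averaging lemma \cite{DL}, the velocity averages of $F_n$, and hence of $f_n$, converge strongly. So $f_n(v_*)F_n(v)$ converges weakly-$*$ to $F(v_*)F(v)$, and \eqref{weak} follows.

Finally, insert $(F_n'-F_n)^2\ge2(F_n'-F_n)\varphi-\varphi^2$ in \eqref{energy}, where $\varphi(t,x,v,v_*,\sigma)$ is continuous with compact support in $\{0<\theta<\pi,\ v\ne v_*\}$. The resulting terms are at most bilinear, so they pass to the limit. For the term containing $F_n'$ we first change variables from $v$ to $v'$. Taking the supremum over $\varphi$ gives $\int BF_*(F'-F)^2\le C$. By Lemma \ref{known}(c), $F\in L^2((0,T)\times\Omega;H^s(B_R))$. \qed

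\smallskip
Below we apply Proposition \ref{exist} to data $\mu+\eps\phi$ with $0\le\eps\phi\le1$ and $\phi$ supported in $\{|v|\le2\}$. The numbers $T,N,M_0$ are then independent of $\eps$ and $\phi$.

\subsection{Formation of discontinuities: proof of Theorem \ref{sharp}(i)}
Since $\Omega$ is connected and not convex, there are $x_0\in\partial\Omega$ and a unit tangent vector $v_0$ with $\kappa_0=\nabla^2d(x_0)(v_0,v_0)>0$. Since $s<1/2$, we can fix $p\in(1,2)$ with $2sp<1$. For small $t_0>0$ we have $d(x_0\mp t_0v_0)\ge\kappa_0t_0^2/4$. Hence the two sets
\[
Z_\pm=\big\{|x-(x_0\mp t_0v_0)|\le2t_0^{1+p},\ |v\mp v_0|\le2t_0^p\big\}
\]
are compact subsets of $\Omega\times\R^3$. Choose $\phi$ equal to $1$ on $Z_+$ and supported in $\{|v-v_0|\le1\}$. Then
\begin{equation}\label{init}
|F_0-\ell_\pm|\le Ct_0^p\ \text{ on }Z_\pm,\qquad\ell_+=\mu(v_0)+\eps,\quad\ell_-=\mu(v_0).
\end{equation}

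Let $0<\eta\le t_0^p$ and $v_\eta=\pm v_0-\eta\nu(x_0)$. For $\tau=t_0-t\in(0,t_0]$ put
\[
X=x-x_0+\tau v_\eta,\qquad V=v-v_\eta,\qquad S=\frac{|V|^2}{\tau^{2p}}+\frac{|X|^2}{\tau^{2+2p}} .
\]
The cusp $\{S\le1\}$ does not meet the wall. Indeed, on it Taylor's formula gives, for small $t_0$,
\[
d(x)\ge\eta\tau+\frac{\kappa_0}4\tau^2-\tau^{1+p}>0 .
\]
Its section at $t=0$ lies in $Z_\pm$. Since $\T\tau=-1$ and $\T X=V$,
\[
\tau\,\T S=2p\frac{|V|^2}{\tau^{2p}}+(2+2p)\frac{|X|^2}{\tau^{2+2p}}+2\frac{X\cdot V}{\tau^{1+2p}}\ge0 .
\]
Let $Y=\chi(S)$, where $\chi$ is smooth and nondecreasing, vanishes near $0$ and equals $1$ on $[1,\infty)$. Then $\T Y\ge0$ and $|D_hY|\le C\min(1,|h|^2\tau^{-2p})$. So $|LY|\le C\tau^{-2sp}$ in the cusp, and this is integrable in time.

For large $C_1$, the function
\[
U=Ct_0^p+(N+2)Y+C_1\big(t_0^{1-2sp}-\tau^{1-2sp}\big)
\]
satisfies $(\T-L)U\ge c_FF$ in the cusp. By \eqref{init}, it dominates $|F-\ell_\pm|$ at $t=0$, and it does so everywhere outside the cusp. Lemma \ref{comp} on $[0,t_2]$, for every $t_2<t_0$, gives $|F-\ell_\pm|\le U$. On the axis of the cusp $Y=0$. Let $\tau\to0$ along the axis. Since $(t_0,x_0,v_\eta)\in\Sigma_+$, Lemma \ref{out} yields
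\[
\big|F(t_0,x_0,\pm v_0-\eta\nu)-\ell_\pm\big|\le Ct_0^{1-2sp}\le\eps/4 ,
\]
provided $t_0$ was chosen small in terms of $\eps$. The boundary condition has not been used so far.

On the incoming side, $F(t_0,x_0,\pm v_0+\eta\nu)\to G(t_0,x_0,\pm v_0)$ as $\eta\downarrow0$. For both boundary conditions this limit is the same for the two signs, because $\mu$ is even. It therefore differs from $\ell_+$ or from $\ell_-$ by at least $\eps/2$. The conclusion holds with the corresponding choice of $v_1=\pm v_0$. \qed

\subsection{Optimality of the exponent: proof of Theorem \ref{sharp}(ii)}\label{s63}
Choose $x_0\in\partial\Omega$ at which $\Omega$ has a supporting plane, so that $(x-x_0)\cdot\nu_0\ge0$ on $\overline\Omega$, where $\nu_0=\nu(x_0)$. Let $K^\mu$ be the frozen kernel of the Maxwellian $\mu$ at $v=0$, and let $\mathsf c$ be its symbol at $\nu_0$. Take $\kappa=0$, and choose $\alpha\in(\frac s{1+s},\alpha_1)$ so close to $\frac s{1+s}$ that $\alpha<\min(1,2s)$ and
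\[
\sin\Delta<0<\sin(\Delta+\pi\alpha).
\]
Let $u$ be given by Proposition \ref{bar}, and fix $\alpha'$ with $\alpha<\alpha'<\min(1,2s,2\alpha)$.

\smallskip
\emph{Step 1) The kernel is close to $K^\mu$.}
Apply Lemma \ref{comp} with $U=\pm\mu+\eps+C_\eps t$. The set $\{\pm F>U\}$ is bounded in $v$ by \eqref{bounds}, and we obtain $|F-\mu|\le\eps+C_\eps t$, whatever $\phi$ is. Use this in \eqref{kdiff}, with $\mu$ in place of $F(t_0,x_0,\cdot)$ and $v_0=0$. Given $\eta_0>0$, we find that for all small $\eps$,
\begin{equation}\label{freeze2}
\int\omega_\rho\,|K_z-K^\mu|\,dh\le\eta_0\rho^{\alpha-2s}
\end{equation}
whenever $t$, $|v|$ and $\rho$ are small in terms of $\eps$ and $\eta_0$.

\smallskip
\emph{Step 2) A subsolution.}
Let $\Lambda$ be large, $r$ small, and $t_0=r^{2s}/\Lambda$. We work in $r$-coordinates at $(t_0,x_0,0)$, in which the initial time is $-1/\Lambda$. Put $y=x\cdot\nu_0\ge0$, $w=v\cdot\nu_0$, and
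\[
W_\iota=u(y+\iota^m,w)-e^{1+\Lambda t}\,\Pi_\iota^{\alpha'},\qquad W=W_0,\qquad-1/\Lambda\le t\le0 .
\]
By Proposition \ref{bar}(a), $W_\iota\le W+C_1\iota^\alpha$ and $W\le C\Pi^\alpha-\Pi^{\alpha'}\le C_2$. Set $\eps_1=\eps/C_2$, and choose $R_\eps$ so that $\eps_1W\le-1$ for $\Pi\ge R_\eps$.

Consider the region $\Pi\le R_\eps$, and let $\rho=(y+\iota^m)^{1/m}+|w|\le C\Pi_\iota$. For small $r$, Proposition \ref{bar}(a),(b), together with \eqref{freeze2} and \eqref{Pi}, gives
\[
(\T-L)W_\iota\le-(c-C\eta_0)\rho^{\alpha-2s}+C\Pi_\iota^{\alpha'-2s}-\Lambda\Pi_\iota^{\alpha'} .
\]
Here $c$ and $C$ do not depend on $\eps$, $\Lambda$ or $r$. Fix $\eta_0\le c/(2C)$. The first term is then at most $-c'\Pi_\iota^{\alpha-2s}$, and it dominates where $\Pi_\iota$ is small. The last term dominates elsewhere once $\Lambda$ is large. We fix $\Lambda$ so that $(\T-L)W_\iota\le-1$. The function
\[
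V=\mu+\eps_1(W_\iota-C_1\iota^\alpha)\le\mu+\eps_1W ,
\]
in which $\mu$ is evaluated at the original velocity, then satisfies $(\T-L)V\le-\eps_1+Cr^{2s}\le0$ in this region for small $r$. Outside the region, $V\le0\le F$.

\smallskip
\emph{Step 3) Boundary and initial values.}
On $(\Sigma_-\cup\Sigma_0)\cap\{\Pi\le R_\eps\}$, the smoothness of $\partial\Omega$ gives, in our coordinates,
\[
0\le y\le Cr^m\Pi^{2m},\qquad w\ge-Cr^m\Pi^{1+m}.
\]
By Proposition \ref{bar}(c), $u(0,w_+)\le0$. By Proposition \ref{bar}(a) and $\alpha'\le2\alpha$, it follows that for small $r$,
\[
u(y,w)\le C\big(r\Pi^2+r^m\Pi^{1+m}\big)^\alpha\le\tfrac12\Pi^{\alpha'} .
\]
Hence $W\le-\frac12\Pi^{\alpha'}$ there, and $V\le\mu=G$ on all of $\Sigma_-$.

The same bound holds at the initial time, where $\Pi>0$. So at that time the compact set $\{W\ge0\}\cap(\overline\Omega\times\R^3)$ does not meet the incoming or grazing boundary. We choose $\phi$ equal to $1$ on this set, vanishing near the incoming and grazing boundary, and supported where the original velocity is at most $1$. Then $V\le\mu+\eps\phi=F_0$ initially.

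\smallskip
\emph{Step 4) Conclusion.}
Lemma \ref{comp}, with the minus sign and $U=-V$, gives $F\ge V$. Letting $\iota\to0$, we get $F\ge\mu+\eps_1W$ in the interior, and by Lemma \ref{out} also on $\Sigma_+$ up to time $t_0$. We return to the original variables and use Proposition \ref{bar}(c). For small $\eta>0$,
\[
F(t_0,x_0,-\eta\nu_0)-\mu(\eta\nu_0)\ge\eps_1\Big(C_0\sin(\Delta+\pi\alpha)\,(\eta/r)^\alpha-e\,(\eta/r)^{\alpha'}\Big)\ge c_*\eta^\alpha
\]
with $c_*>0$. On the other hand, $F(t_0,x_0,\eta\nu_0)=\mu(\eta\nu_0)$ by the boundary condition. Since $\alpha<\alpha_1$, the theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{ADVW} R.~Alexandre, L.~Desvillettes, C.~Villani, and B.~Wennberg. Entropy dissipation and long-range interactions. \emph{Arch. Ration. Mech. Anal.}, 152:327--355, 2000.

\bibitem{CS} L.~Caffarelli and L.~Silvestre. Regularity results for nonlocal equations by approximation. \emph{Arch. Ration. Mech. Anal.}, 200:59--88, 2011.

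\bibitem{CLX} J.-L. Chen, W.-X. Li, and C.-J. Xu. Sharp regularization effect for the non-cutoff Boltzmann equation with hard potentials. arXiv:2305.02861.

\bibitem{Deng} D.~Deng. The non-cutoff Boltzmann equation in bounded domains. arXiv:2308.00494.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions. Global weak solutions of Vlasov--Maxwell systems. \emph{Comm. Pure Appl. Math.}, 42:729--757, 1989.

\bibitem{DLL} R.~Duan, W.-X. Li, and L.~Liu. Gevrey regularity of mild solutions to the non-cutoff Boltzmann equation. \emph{Adv. Math.}, 395:108159, 2022.

\bibitem{FR} X.~Fern\'andez-Real and X.~Ros-Oton. The obstacle problem for the fractional Laplacian with critical drift. \emph{Math. Ann.}, 371:1683--1735, 2018.

\bibitem{Guo} Y.~Guo. Decay and continuity of the Boltzmann equation in bounded domains. \emph{Arch. Ration. Mech. Anal.}, 197:713--809, 2010.

\bibitem{GKTT} Y.~Guo, C.~Kim, D.~Tonon, and A.~Trescases. Regularity of the Boltzmann equation in convex domains. \emph{Invent. Math.}, 207:115--290, 2017.

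\bibitem{HST} C.~Henderson, S.~Snelson, and A.~Tarfulea. Self-generating lower bounds and continuation for the Boltzmann equation. \emph{Calc. Var. Partial Differential Equations}, 59:191, 2020; and Classical solutions of the Boltzmann equation with irregular initial data, arXiv:2207.03497.

\bibitem{HJV} H.~J. Hwang, J.~Jang, and J.~J.~L. Vel\'azquez. The Fokker--Planck equation with absorbing boundary conditions. \emph{Arch. Ration. Mech. Anal.}, 214:183--233, 2014.

\bibitem{IS} C.~Imbert and L.~Silvestre. The weak Harnack inequality for the Boltzmann equation without cut-off. \emph{J. Eur. Math. Soc.}, 22:507--592, 2020.

\bibitem{IS2} C.~Imbert and L.~Silvestre. Global regularity estimates for the Boltzmann equation without cut-off. \emph{J. Amer. Math. Soc.}, 35:625--703, 2022.

\bibitem{Kim} C.~Kim. Formation and propagation of discontinuity for Boltzmann equation in non-convex domains. \emph{Comm. Math. Phys.}, 308:641--701, 2011.

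\bibitem{KW} K.~Kim and M.~Weidner. Kinetic Fokker--Planck equations with Maxwell boundary conditions. arXiv:2607.20076.

\bibitem{LLW} W.-X. Li, L.~Liu, and H.~Wang. On the radius of analyticity and Gevrey regularity for the Boltzmann equation. arXiv:2601.13560.

\bibitem{OS} Z.~Ouyang and L.~Silvestre. Conditional $L^\infty$ estimates for the non-cutoff Boltzmann equation in a bounded domain. \emph{Arch. Ration. Mech. Anal.}, 248, 2024.

\bibitem{OW} Z.~Ouyang and L.~Wu. Global well-posedness of Landau equation in bounded domains. arXiv:2610.40517.

\bibitem{PS} C.~Profeta and T.~Simon. Persistence of integrated stable processes. \emph{Probab. Theory Related Fields}, 162:463--485, 2015.

\bibitem{RW} X.~Ros-Oton and M.~Weidner. Optimal regularity for kinetic Fokker--Planck equations in domains. Preprint, 2025.

\bibitem{Sil1} L.~Silvestre. A new regularization mechanism for the Boltzmann equation without cut-off. \emph{Comm. Math. Phys.}, 348:69--100, 2016.

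\bibitem{Sil2} L.~Silvestre. H\"older estimates for kinetic Fokker--Planck equations up to the boundary. \emph{Ars Inven. Anal.}, 2022.

\bibitem{Zhu} Y.~Zhu. Regularity of kinetic Fokker--Planck equations in bounded domains. \emph{Ann. H. Lebesgue}, 7, 2024.

\end{thebibliography}
\end{document}
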